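\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Nbar}{\overline N}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbb E}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ctop}{\chi_{\mathrm{top}}}
\newcommand{\corb}{\chi_{\mathrm{orb}}}
\newcommand{\Ch}{\mathrm{Ch}}

\begin{document}

\title[Euler Characteristics of Moduli Spaces of Stable Curves]
{Emergent Geometry and Large Genus Asymptotics of the Euler Characteristics of $\overline{\mathcal M}_{g,n}$}
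\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large genus asymptotics of the topological and the orbifold Euler characteristic of the Deligne--Mumford compactification $\Mbar_{g,n}$. For fixed $n$, both are asymptotic to $e^{-2\pi^2}$ times the orbifold Euler characteristic of $\cM_{g,n}$. More generally, we prove a formula with relative error $O(1/g)$, uniformly for $n\leq 8g$. The proof estimates the free energies as meromorphic functions on a spectral curve. It follows that the Euler characteristics alternate in sign for large $g$, and that the tautological classes span a super-exponentially small part of the cohomology. We also disprove the positivity conjecture for the lattice point polynomials of Do and Norbury.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}

A moduli space of curves has two Euler characteristics: the alternating sum $\ctop$ of its Betti numbers, and the orbifold Euler characteristic $\corb$ of the stack. For smooth curves, Harer and Zagier \cite{hz} proved that
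\[
\corb(\cM_g)=\frac{B_{2g}}{2g(2g-2)},\qquad
\ctop(\cM_g)\sim\corb(\cM_g)\quad (g\to\infty).
\]
Hence the total Betti number of $\cM_g$ grows super-exponentially.

For the compactification $\Mbar_{g,n}$, exact generating series have long been available. They are due to Manin \cite{ma} in genus zero, and to Getzler--Kapranov \cite{gk} and Bini--Harer \cite{bh} in general. Wang and Zhou \cite{wz1,wz2} found recursions and formulas in fixed genus, and related the orbifold series to topological 1D gravity. These results compute any given value. As far as we know, they have not led to the order of growth, or even the sign, for large $g$.

The first values are positive. For instance, $\ctop(\Mbar_g)=6,32,200$ for $g=2,3,4$. Positivity is also part of a stronger conjecture. Do and Norbury \cite{dn} introduced quasi-polynomials $\Nbar_{g,n}(b_1,\dots,b_n)$ that count lattice points in $\Mbar_{g,n}$. Their top coefficients are $\psi$-class intersection numbers up to positive factors, and their constant term is $\corb(\Mbar_{g,n})$. The computed examples led to the conjecture that all their coefficients are non-negative, see \cite{dn,cdm}.

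The difficulty of the large genus problem is cancellation. The stratum of irreducible curves with $k$ nodes contributes about $(-2\pi^2)^k/k!$ times $\corb(\cM_g)$. These factors add up to $e^{-2\pi^2}\approx 2.7\times10^{-9}$. One has to control the other strata, whose number is super-exponential, and the curves with automorphisms. When $n$ is proportional to $g$, the rational tails even change the exponential rate.

We solve this problem by expanding a formal Gaussian integral around its critical point, which traces out a spectral curve. This resembles the scheme that Wang, Yang and Zhang \cite{wyz} applied to the generalized Br\'ezin--Gross--Witten tau-functions, within Zhou's framework of emergent geometry \cite{zhou1}. In that scheme, the genus zero Virasoro constraints are encoded in the special deformation of a spectral curve. The higher genus generating series are then rewritten in a uniformizing coordinate, in which their only pole is at the ramification point. Here we estimate the analogous functions on the whole curve. The plan is:
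\[
\begin{array}{ccc}
\text{Virasoro constraints}&\longrightarrow&\text{special deformation and spectral curve}\\[2pt]
&&\downarrow\\[2pt]
\text{asymptotics of }\chi(\Mbar_{g,n})&\longleftarrow&\text{large genus estimate on the curve.}
\end{array}
\]
The BKP-affine coordinates and the Eynard--Orantin recursion of \cite{wyz} will not be needed.

\subsection{Description of the main results}

From now on, $\chi$ stands for either $\ctop$ or $\corb$, and we write $\chi_{g,n}=\corb(\cM_{g,n})$. Put
\begin{equation}\label{eq-r}
r(u)=2-(2+u)e^{-u},\qquad
\Lambda(u)=\frac{r(u)}{r'(u)}=\frac{2e^u-2-u}{1+u}.
\end{equation}
Since $\Lambda'(u)=(1+2ue^u)/(1+u)^2$, the function $\Lambda$ is an increasing bijection of $[0,\infty)$. The function
\begin{equation}\label{eq-D}
D(\alpha)=1+\min_{u>0}\Big(u-\alpha\log\frac{r(u)}{e-2}\Big),\qquad \alpha>0,
\end{equation}
is concave. It tends to $1$ as $\alpha\to0$ and to $-\infty$ as $\alpha\to\infty$, so it has a unique zero $\alpha_c\approx4.21$.

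\begin{Theorem}\label{thm-main}
Fix $\alpha_1<\alpha_c$. For $0\leq n\leq\alpha_1(2g-2)$, define $u\geq0$ by $\Lambda(u)=n/(2g-2)$. Then, as $g\to\infty$ and uniformly in $n$,
\begin{equation*}
\begin{split}
\chi(\Mbar_{g,n})={}&(-1)^n\frac{B_{2g}}{2g(2g-2)}
\Big(\frac{2g-2}{1+u}\Big)^{n}e^{(2g-2+n)u-n}\\
&\times\frac{1+u}{\sqrt{1+2ue^u}}\,
\exp\Big(-\frac{2\pi^2}{1+u}\Big)\big(1+O(g^{-1})\big).
\end{split}
\end{equation*}
In particular, this holds for $0\leq n\leq8g$.
\end{Theorem}

\begin{Corollary}\label{cor-fixed}
For $0\leq n\leq\sqrt g$,
\[
\chi(\Mbar_{g,n})=e^{-2\pi^2}\,\corb(\cM_{g,n})\Big(1+O\Big(\frac{1+n^2}{g}\Big)\Big).
\]
\end{Corollary}

The formula comes from the spectral curve
\begin{equation}\label{eq-curve}
y=2x-(1+x)\log(1+x),
\end{equation}
which is uniformized by $x=e^{-u}-1$, $y=-r(u)$. The function $y$ has a single ramification point, at $u=-1$. In \S\ref{sec-gauss} we define free energies $F_g$. They are the series $\sum_n\chi(\Mbar_{g,n})y^n/n!$, apart from a correction to the constant term in the topological case.

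\begin{Theorem}\label{thm-curve}
For $g\geq2$, the series $F_g$ becomes a polynomial in $e^{\pm u}$ and $(1+u)^{-1}$ under the substitution $y=-r(u)$. Uniformly for $u$ in compact subsets of $\bC\setminus\{-1\}$,
\[
F_g=\chi_{g,0}\,e^{(2g-2)u}\Big(\exp\Big(-\frac{2\pi^2}{1+u}\Big)+O(g^{-1})\Big).
\]
\end{Theorem}

We give two applications. The first concerns the rational cohomology $H^*$ of $\Mbar_{g,n}$ and its tautological subring $RH^*$. Odd classes and non-tautological algebraic classes were constructed in \cite{pi} and \cite{gp}. The next result compares the sizes of the two rings.

\begin{Corollary}\label{cor-coh}
There are constants $c,C>0$ such that, for all large $g$ and all $0\leq n\leq8g$:
\begin{enumerate}
\item $\chi(\Mbar_{g,n})$ has the sign $(-1)^{g+n-1}$;
\item $\dim H^*(\Mbar_{g,n})\geq c^g(2g)!\,n!$, whereas $\dim RH^*(\Mbar_{g,n})\leq C^g\,g!\,n!$;
\item the same lower bound holds for the odd cohomology if $n\geq1$ or $g$ is even, and for the even cohomology if $n\geq1$ or $g$ is odd.
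\end{enumerate}
\end{Corollary}

The second application answers the positivity question.

\begin{Theorem}\label{thm-dn}
The positivity conjecture for $\Nbar_{g,n}$ is false. The constant term is negative for all large $g$ and all $1\leq n\leq8g$ with $g+n$ even. Moreover, for $g\geq1$ and even $b$,
\[
\Nbar_{g,1}(b)=\frac{b^{6g-4}-\frac25(3g-2)(12g^2-67g+5)\,b^{6g-6}+\cdots}{2^{5g-4}\,24^g\,g!\,(3g-2)!},
\]
so $\Nbar_{g,1}$ has a negative coefficient for every $g\geq6$.
\end{Theorem}

\begin{Remark}
We do not treat $n/(2g-2)\geq\alpha_c$. In that range our contour integral is no longer dominated by the saddle point $u$, because of the ramification point. We also do not determine the first genus for which $\chi(\Mbar_g)$ is negative.
\end{Remark}

\begin{Remark}
Several ingredients come from earlier work. Equation \eqref{eq-curve} is the genus zero functional equation of \cite{ma}. The Virasoro constraints of 1D gravity and the expansion around the critical point are developed in \cite{zhou2,wz2}. The description of traces by cyclic covers follows \cite{hz,go}. The last step of Lemma \ref{lem-key} is a case of Bender's theorem \cite{be}. Euler characteristics of moduli spaces of graphs were estimated through formal Gaussian integrals in \cite{bv}. Exponential factors like the one in Theorem \ref{thm-curve} are familiar from the non-rigorous instanton calculus of topological strings \cite{gm}, which we do not use.
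\end{Remark}

Here is the layout of the paper. In \S\ref{sec-pre} we recall the generating series and bound the contribution of automorphisms. In \S\ref{sec-curve} we derive the spectral curve and express the free energies on it. Theorem \ref{thm-curve} is proved in \S\ref{sec-large}, and Theorem \ref{thm-main} in \S\ref{sec-saddle}. The applications are in \S\ref{sec-app}.

\section{Preliminaries of Euler Characteristics of Moduli Spaces}\label{sec-pre}

In this section we write both Euler characteristics of $\Mbar_{g,n}$ as formal Gaussian integrals and bound the coefficients of the integrands. Sums over $(g,n)$ are always restricted to $2g-2+n>0$. The letter $C$ denotes a constant that may change from line to line.

\subsection{The Harer--Zagier formula}

With $\ell=2g-2+n$ and $\zeta(0)=-\frac12$, the formula of \cite{hz} reads
\begin{equation}\label{eq-hz}
\chi_{g,n}=(-1)^n\frac{(2g-1)B_{2g}}{(2g)!}(\ell-1)!
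=(-1)^{g+n-1}\frac{2\zeta(2g)(2g-1)}{(2\pi)^{2g}}(\ell-1)!.
\end{equation}
It gives
\begin{equation}\label{eq-hzbound}
|\chi_{g,n}|\leq \ell!\,(2\pi)^{n-\ell},\qquad
\frac{|\chi_{g,n}|}{n!}\leq2^{2g+n}(2g)!,\qquad
|\chi_{g,0}|\asymp\frac{(2g-2)!}{(2\pi)^{2g-2}}.
\end{equation}
Put $V_g(x)=\sum_n\chi_{g,n}x^n/n!$ and $V(x;\ep)=\sum_g\ep^{2g-2}V_g(x)$. Since $\chi_{g,n+1}=-\ell\,\chi_{g,n}$, we have
\begin{equation}\label{eq-Vder}
V_g^{(m)}(x)=\chi_{g,m}(1+x)^{2-2g-m}\qquad(2g-2+m>0).
\end{equation}
In particular, $V_0''(x)=\log(1+x)$ and $V_0'(x)=(1+x)\log(1+x)-x$.

\subsection{Free energies as Gaussian integrals}\label{sec-gauss}

Let $p_1,p_2,\dots$ be variables, and put $p_\nu=\prod_ip_{\nu_i}$ for a partition $\nu$. For $\sigma\in S_n$ with cycle type $\nu$, put $p_\sigma=p_\nu$. Define
\[
\Ch_g(p)=\sum_n\frac1{n!}\sum_{\sigma\in S_n}\sum_i(-1)^i\,
\mathrm{tr}\big(\sigma\,|\,H^i_c(\cM_{g,n};\bQ)\big)\,p_\sigma ,
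\qquad \Ch=\sum_g\ep^{2g-2}\Ch_g .
\]
Define $\overline{\Ch}$ in the same way from $\Mbar_{g,n}$. For a series $f(p_1,p_2,\dots;\ep)$, write $f^{[k]}=f(p_k,p_{2k},\dots;\ep^k)$. The stratification of $\Mbar_{g,n}$ by stable graphs gives the following two formulas. The first is \cite[Theorem 8.13]{gk} applied to $H_c^*(\cM_{g,n})$, and the second is Wick's formula, see \cite{bh}.

\begin{Theorem}[\cite{gk,bh}]\label{thm-gk}
Let $\Delta=\sum_{k\geq1}\ep^{2k}\big(\frac k2\pd_{p_k}^2+\pd_{p_{2k}}\big)$. Then
\begin{align*}
\exp\Big(\sum_{k\geq1}\frac1k\overline{\Ch}^{[k]}\Big)&=e^{\Delta}\exp\Big(\sum_{k\geq1}\frac1k\Ch^{[k]}\Big),\\
\exp\Big(\sum_{g,n}\ep^{2g-2}\corb(\Mbar_{g,n})\frac{y^n}{n!}\Big)&=e^{\frac12\ep^2\pd_y^2}\exp V(y;\ep).
\end{align*}
\end{Theorem}

Let $\eta_1,\eta_2,\dots$ be independent standard normal variables. Put $\xi_k=\sqrt k\,\eta_k$ for odd $k$, and $\xi_k=1+\sqrt k\,\eta_k$ for even $k$. Then $e^\Delta$ acts by replacing each $p_k$ with $p_k+\ep^k\xi_k$ and taking the expectation $\bE$. Set
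\[
U=V(p_1;\ep)\ \text{ in the orbifold case},\qquad
U=\sum_{k\geq1}\frac1k\Ch^{[k]}\ \text{ in the topological case}.
\]
The free energies $F_g$ are defined by
\begin{equation}\label{eq-F}
\sum_{g\geq0}\ep^{2g-2}F_g=\log\bE\exp U(y+\ep\eta_1,\ep^2\xi_2,\ep^3\xi_3,\dots;\ep).
\end{equation}
All series here are graded by $\deg y=\deg\ep=1$ and have finitely many terms in each degree. The exponent has positive degree, and $\bE$ is applied to each coefficient.

Setting $p=(y,0,0,\dots)$ in Theorem \ref{thm-gk}, we obtain for $g\geq2$
\begin{equation}\label{eq-coeff}
\chi(\Mbar_{g,n})=\pd_y^nF_g\big|_{y=0},
\end{equation}
with one exception. In the topological case with $n=0$, M\"obius inversion gives instead
\begin{equation}\label{eq-mobius}
\ctop(\Mbar_g)=\sum_{k\,|\,g-1}\frac{\mu(k)}k\,F_{1+(g-1)/k}\big|_{y=0}.
\end{equation}

\subsection{The contribution of automorphisms}

Write
\[
T_g(p)=\Ch_g(p)-V_g(p_1)=\sum_\nu c_g(\nu)\,p_\nu .
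\]

\begin{Lemma}\label{lem-aut}
If $\nu$ has more than $2g+2$ parts equal to $1$, then $c_g(\nu)=0$. In all cases, $|c_g(\nu)|\leq C^{\ell}(g+1)!$, where $\ell=2g-2+|\nu|$.
\end{Lemma}

\begin{proof}
The alternating trace of $\sigma$ equals the compactly supported Euler characteristic of its fixed locus in the coarse moduli space. Consider the stack of pointed curves $(\Sigma,z_1,\dots,z_n)$ together with an automorphism $\phi$ of $\Sigma$ such that $\phi(z_i)=z_{\sigma(i)}$. It maps onto the fixed locus. Each fibre is the quotient of a torsor under the finite group $\mathrm{Aut}(\Sigma,z)$ by that group, so it has orbifold Euler characteristic $1$. Hence the trace equals $\corb$ of this stack.

The part with $\phi=\mathrm{id}$ contributes $V_g(p_1)$. Therefore $c_g(\nu)$ is $\corb$ of the stack of triples $(\Sigma,S,\phi)$, where $\phi\neq\mathrm{id}$ acts on the finite set $S\subset\Sigma$ with cycle type $\nu$. Such a $\phi$ has finite order and at most $2g+2$ fixed points. This proves the first claim.

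Let $d\geq2$ be the order of $\phi$, and let $h$ be the genus of $\Sigma/\langle\phi\rangle$. Call a point of the quotient special if it is a branch point or lies in the image of $S$. Let $s$ be the number of special points. The Riemann--Hurwitz formula gives
\[
\frac\ell d=2h-2+\sum_{i=1}^s\Big(1-\frac1{e_i}\Big),
\]
where $e_i=\infty$ on the image of $S$, and $e_i\geq2$ at the other special points. A positive number of this form is at least $1/42$. Hence
\[
d\leq42\ell,\qquad 2h-2+s>0,\qquad 2h+s\leq 2\ell/d+4.
\]
Riemann--Hurwitz for the closed curves also gives $2h\leq g+1$.

Fix $(d,h,s)$ and order the special points. A triple is determined by the pointed quotient curve, the monodromy homomorphism to $\mathbb Z/d$, and the subset of special points that come from $S$. So we obtain a finite \'etale cover of $\cM_{h,s}$ of degree at most $2^sd^{2h+s}$. By \eqref{eq-hzbound}, its contribution to $c_g(\nu)$ is at most
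\[
2^sd^{2h+s}\frac{|\chi_{h,s}|}{s!}\leq 2^s\,d^4e^{\ell}\,2^{2h+s}(2h)!\leq C^\ell(g+1)!
\]
in absolute value, where we used $d^{2/d}\leq e$. There are $O(\ell^3)$ choices of $(d,h,s)$.
\end{proof}

\section{Emergence of the Spectral Curve}\label{sec-curve}

In this section we obtain the curve \eqref{eq-curve} from Virasoro constraints, in parallel with \cite[\S4]{wyz}. We then use the two lowest constraints to rewrite \eqref{eq-F} in the coordinate $u$.

\subsection{Virasoro constraints and the special deformation}

The integral over $\eta=\eta_1$ in \eqref{eq-F} is a specialization of the partition function of topological 1D gravity,
\[
Z(\mathbf t)=\bE\exp\Big(\ep^{-2}\sum_{k\geq1}t_k(\ep\eta)^k\Big)
=\exp\sum_{g\geq0}\ep^{2g-2}\mathcal F_g(\mathbf t).
\]
The identity $\bE[\eta f(\eta)]=\bE f'(\eta)$ gives the Virasoro constraints $L_mZ=0$ for $m\geq-1$, where
\[
L_m=(m+1)\ep^2\pd_m+\sum_{k\geq1}(kt_k-\delta_{k,2})\,\pd_{k+m}.
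\]
Here $\pd_j=\pd/\pd t_j$ for $j\geq1$, the symbol $\pd_0$ means multiplication by $\ep^{-2}$, and the first term is absent for $m=-1$.

Put $w_0=1$, and $w_j=\pd_j\mathcal F_0$ for $j\geq1$. We define the special deformation to be
\[
Y(z)=S(z)+2\ep^2\sum_{j\geq0}w_jz^{-j-1},\qquad
S(z)=\sum_{k\geq1}(kt_k-\delta_{k,2})z^{k-1}.
\]
The subscript $-$ will denote the part with negative powers of $z$.

\begin{Proposition}
The genus zero Virasoro constraints are equivalent to $(Y^2)_-=O(\ep^4)$. Their unique solution is
\[
Y(z)=S(z)+\frac{2\ep^2}{z-x},
\]
where $x$ is the power series in $\mathbf t$ without constant term that satisfies $S(x)=0$.
\end{Proposition}

\begin{proof}
The leading order of $L_mZ=0$ is $\sum_k(kt_k-\delta_{k,2})w_{k+m}=0$. The left side is the coefficient of $4\ep^2z^{-m-2}$ in $Y^2$. These equations can be written as $w_{m+2}=\sum_kkt_kw_{k+m}$, so they determine the $w_j$ by induction on the degree in $\mathbf t$. The choice $w_j=x^j$ turns the left side into $x^{m+1}S(x)=0$.
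\end{proof}

In our problem, $\bE f(y+\ep\eta)=e^{-y^2/2\ep^2}\,\bE[e^{y\eta/\ep}f(\ep\eta)]$. So, to leading order in $\ep$, the couplings are $t_1=y$, $t_2=0$ and $t_k=\chi_{0,k}/k!$ for $k\geq3$. The equation $S(x)=0$ becomes
\begin{equation}\label{eq-saddle}
x-y=V_0'(x),
\end{equation}
which is the curve \eqref{eq-curve}. With $x=e^{-u}-1$, we have $y=-r(u)$ and $V_0''(x)=-u$.

\subsection{Free energies on the spectral curve}

The constraints $L_{-1}$ and $L_0$ generate the translations and the dilations of $\eta$. Their finite forms are the Gaussian changes of variable
\begin{equation}\label{eq-flows}
\begin{split}
\bE\big[e^{a\eta}f(\eta)\big]&=e^{a^2/2}\,\bE f(\eta+a),\\
\bE\big[e^{b\eta^2/2}f(\eta)\big]&=(1-b)^{-1/2}\,\bE f\big(\eta/\sqrt{1-b}\big).
\end{split}
\end{equation}
They hold for polynomials $f$ as identities of formal series in $a$ and $b$. We use the first to move the pole of the special deformation to the origin, and the second to normalize the variance.

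In the topological case, let $P(p_1)p_2$ be the sum of the monomials of the form $p_1^mp_2$ in $T_0$. By Lemma \ref{lem-aut}, $P$ is a polynomial, and $P(0)=0$ by stability. In the orbifold case, put $P=0$. For $\ell\geq1$, let $U_\ell$ be the coefficient of $\ep^\ell$ in $U$ after the substitution
\begin{equation}\label{eq-subst}
p_1=x+\frac{\ep\,\eta_1}{\sqrt{1+u}},\qquad
p_2=\ep^2\big(\xi_2+2P(x)\big),\qquad
p_k=\ep^k\xi_k\quad(k\geq3),
\end{equation}
where $x=e^{-u}-1$. By \eqref{eq-Vder}, we have $U_\ell=Q_\ell+R_\ell$ with
\begin{equation}\label{eq-Q}
Q_\ell=e^{\ell u}\sum_{2g-2+m=\ell}\frac{\chi_{g,m}}{m!}\Big(\frac{\eta_1}{\sqrt{1+u}}\Big)^m .
\end{equation}
The remainder $R_\ell$ vanishes in the orbifold case. In the topological case it comes from the $T_g$ and from the $\Ch^{[k]}$ with $k\geq2$. It is a finite sum, because each $T_g$ has bounded degree in $p_1$.

\begin{Proposition}\label{prop-unif}
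For $g\geq2$ and $y=-r(u)$,
\begin{equation}\label{eq-unif}
F_g=[\ep^{2g-2}]\,\log\bE\exp\Big(\sum_{\ell\geq1}\ep^\ell U_\ell\Big).
\end{equation}
In particular, $F_g$ is a polynomial in $e^{\pm u}$ and $(1+u)^{-1}$.
\end{Proposition}

\begin{proof}
Regard $x$ and $u$ as power series in $y$. Put $a=(x-y)/\ep$, which has positive degree. By \eqref{eq-flows}, we may replace $\eta_1$ by $\eta_1+a$ in \eqref{eq-F} if we add $-a\eta_1-a^2/2$ to the exponent. The first argument of $U$ becomes $x+\ep\eta_1$.

Expand the exponent in $\ep$ with $x$ fixed, and consider the terms of order at most $0$. Those that do not involve any $\eta_k$ have order $\ep^{-2}$ or $\ep^0$, so they affect only $F_0$ and $F_1$. By Lemma \ref{lem-aut}, $T_0$ contains no pure power of $p_1$. Hence the other terms are
\[
\frac{V_0'(x)-(x-y)}{\ep}\,\eta_1+\frac{V_0''(x)}2\,\eta_1^2+P(x)\,\xi_2 .
\]
The first vanishes by \eqref{eq-saddle}. The second equals $-u\eta_1^2/2$, and \eqref{eq-flows} removes it by replacing $\eta_1$ with $\eta_1/\sqrt{1+u}$. The third is removed by replacing $\xi_2$ with $\xi_2+2P(x)$. The resulting prefactors affect only $F_1$. This proves \eqref{eq-unif}.

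Each $U_\ell$ is a polynomial in $e^{\pm u}$, $\eta_1/\sqrt{1+u}$ and finitely many other $\eta_k$. The odd powers of $\eta_1$ have expectation zero, so the square root disappears.
\end{proof}

From now on, $F_g$ denotes the function of $u\in\bC\setminus\{-1\}$ given by \eqref{eq-unif}. The choice of square root does not matter.

\begin{Example}
In the orbifold case, $F_2=\bE Q_2+\frac12\bE Q_1^2$, that is,
\[
F_2=e^{2u}\Big(\frac5{24(1+u)^3}-\frac1{6(1+u)^2}+\frac{13}{288(1+u)}-\frac1{240}\Big).
\]
This gives the known values $\corb(\Mbar_2)=119/1440$ and $\corb(\Mbar_{2,1})=247/1440$.
\end{Example}

\section{Large Genus Asymptotics on the Spectral Curve}\label{sec-large}

In this section we show that \eqref{eq-unif} is dominated by the single term $\bE Q_{2g-2}$. H\"older's inequality takes the place of a sum over stable graphs. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

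\subsection{A lemma on random power series}

\begin{Lemma}\label{lem-key}
Let $K\geq1$. Suppose that complex random variables $W_1,W_2,\dots$ satisfy, for all $j\geq1$ and all real $q\geq1$,
\begin{align}
\|W_j\|_q&\leq K\,j!\,e^{Kq},\label{eq-H1}\\
\|W_j\|_q&\leq K^j\,q\,\max\big(j,\sqrt{qj}\big)^j.\label{eq-H2}
\end{align}
Then
\[
[\ep^\ell]\,\log\bE\exp\Big(\sum_{j\geq1}\ep^jW_j\Big)=\bE W_\ell+O\big((\ell-1)!\big),
\]
and the implied constant depends only on $K$.
\end{Lemma}

\begin{proof}
Put
\[
E_\ell=\sum_{v\geq1}\frac1{v!}\sum_{j_1+\cdots+j_v=\ell}W_{j_1}\cdots W_{j_v},\qquad A_\ell=\bE E_\ell ,
\]
where all $j_i\geq1$. We must estimate the coefficients of $\log(1+\sum_\ell A_\ell\ep^\ell)$.

\emph{Step 1: a crude bound.} For $j\leq k$, \eqref{eq-H2} gives $\|W_j\|_{2k/j}\leq2k(2Kk)^j$. By H\"older's inequality,
\begin{equation}\label{eq-crude}
\|E_k\|_2\leq(2Kk)^k\sum_{v\geq1}\binom{k-1}{v-1}\frac{(2k)^v}{v!}\leq(K_1k)^k,\qquad K_1=4e^2K.
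\end{equation}
Set $\delta=1/(4K_1)$.

\emph{Step 2: one dominant part.} Consider the terms of $A_\ell$ whose largest part is $\ell-k$, with $1\leq k\leq\delta\ell$. This part is unique, so these terms add up to $\sum_k\bE[W_{\ell-k}E_k]$. We have $(\ell-k)!\leq(\ell-1)!\,(2/\ell)^{k-1}$. By the Cauchy--Schwarz inequality, \eqref{eq-H1} and \eqref{eq-crude}, the sum is at most
\[
Ke^{2K}\sum_{1\leq k\leq\delta\ell}(\ell-k)!\,(K_1k)^k
\leq Ke^{2K}(\ell-1)!\sum_{k\geq1}K_1k\,2^{1-k}=O\big((\ell-1)!\big)
\]
in absolute value.

\emph{Step 3: no dominant part.} Now consider the terms in which every part is smaller than $(1-\delta)\ell$. We apply H\"older's inequality with the exponents $\ell/j_i$. Put
\[
M=\frac{(1-\delta)\ell}{e},\qquad \theta=\frac\delta4,\qquad \gamma=\frac{\theta(1-\delta)}{eK},
\]
and assume that $\ell\geq\gamma^{-2}$.

Call a part $j$ small if $j<\gamma\ell$, and large otherwise. For a small part, \eqref{eq-H2} gives
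\[
\|W_j\|_{\ell/j}\leq\ell\,(K\gamma\ell)^j=\ell\,\theta^jM^j.
\]
For a large part, \eqref{eq-H1} and the inequality $j!\leq ej(j/e)^j$ give
\[
\|W_j\|_{\ell/j}\leq K_2\,\ell\,M^j,\qquad K_2=Ke^{1+K/\gamma}.
\]
There are at most $1/\gamma$ large parts, and each takes at most $\ell$ values. So the terms under consideration contribute at most
\[
M^\ell\exp\Big(\ell\sum_{j\geq1}\theta^j\Big)\sum_{i\leq1/\gamma}\frac{(K_2\ell^2)^i}{i!}
\leq \ell!\,e^{-\delta\ell}\,e^{\delta\ell/2}\,\ell^{O(1)}=O\big((\ell-1)!\big).
\]
The only remaining term of $A_\ell$ is $\bE W_\ell$. Using \eqref{eq-crude} for $\ell<\gamma^{-2}$, we conclude that for all $\ell$,
\[
A_\ell=\bE W_\ell+O\big((\ell-1)!\big),\qquad |A_\ell|\leq K_3\,\ell!,
\]
where $K_3$ depends only on $K$.

\emph{Step 4: the logarithm.} We have $\sum_{j=1}^{\ell-1}j!\,(\ell-j)!\leq4(\ell-1)!$. By induction on $v$, this gives
\[
\sum_{j_1+\cdots+j_v=\ell}j_1!\cdots j_v!\leq4^{v-1}(\ell-v+1)!.
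\]
For $2\leq v\leq\ell$, we also have $(\ell-v+1)!\leq(\ell-1)!/(v-2)!$. Hence the coefficient of $\ep^\ell$ in the logarithm differs from $A_\ell$ by at most $(\ell-1)!\sum_{v\geq2}(4K_3)^v/(v-2)!$.
\end{proof}

\subsection{Estimates for the coefficients $U_\ell$}

In the rest of this section, $u$ lies in a fixed compact subset of $\bC\setminus\{-1\}$, and constants may depend on this set.

\begin{Lemma}\label{lem-R}
For all $\ell\geq1$ and $q\geq1$, we have $\|R_\ell\|_q\leq C^\ell\,q\,(q\ell)^{\ell/2}$.
\end{Lemma}

\begin{proof}
Recall that $\|\eta\|_q\leq\sqrt q$. The random factor that \eqref{eq-subst} attaches to $p_k$ has $L^q$ norm at most $C\sqrt{kq}$. By H\"older's inequality, a product of $N$ such factors, whose indices have sum at most $3\ell$, has $L^q$ norm at most $C^\ell(qN)^{N/2}$. We write $R_\ell$ as a sum of at most $C^\ell$ multiples of such products. They are of two kinds.

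The first kind comes from a monomial $c_g(\nu)p_\nu$ of $T_g$. Suppose that $\nu$ has $m\leq2g+2$ parts equal to $1$, and that we take the random summand of $p_1$ in $j$ of them. Then $\ell=2g-2+j+|\nu|-m$. It follows that
\[
2g\leq\ell+2,\qquad|\nu|\leq\ell+4,\qquad N\leq\ell+2-2g.
\]
By Lemma \ref{lem-aut}, the coefficient $c_g(\nu)\binom mjx^{m-j}$ is at most $C^\ell(g+1)!$ in absolute value. So the norm of this term is at most
\[
C^\ell(\ell+2)^{g+1+N/2}q^{N/2}\leq C^\ell(\ell+2)^{\ell/2+2}q^{\ell/2+1}.
\]

The second kind comes from a monomial $p_\nu$ of $\Ch_g$ inside $\Ch^{[k]}$, with $k\geq2$. Here $\ell=k\ell'$ with $\ell'=2g-2+|\nu|\geq1$, and $N\leq\ell'+2-2g$. The indices have sum $k|\nu|\leq3\ell$. By \eqref{eq-hzbound} and Lemma \ref{lem-aut}, the coefficient is at most $C^\ell(2g)!$. So the norm is at most
\[
C^\ell(\ell'+2)^{\ell'+2}q^{\ell'/2+1}.
\]
Since $\ell'\leq\ell/2$, both kinds satisfy the stated bound.
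\end{proof}

\begin{Lemma}\label{lem-W}
The variables $W_\ell=(2\pi e^{-u})^\ell U_\ell$ satisfy \eqref{eq-H1} and \eqref{eq-H2}, with $K$ independent of $u$.
\end{Lemma}

\begin{proof}
We treat $Q_\ell$ and $R_\ell$ separately. The first bound in \eqref{eq-hzbound} gives
\[
|(2\pi e^{-u})^\ell Q_\ell|\leq\ell!\,e^{C|\eta_1|}.
\]
Since $\|e^{C|\eta_1|}\|_q\leq2e^{C^2q/2}$, this proves \eqref{eq-H1} for $Q_\ell$.

Put $M=\max(\ell,\sqrt{q\ell})$. By the second bound in \eqref{eq-hzbound}, each term of \eqref{eq-Q} has norm at most
\[
C^\ell(2g)!\,(qm)^{m/2}\leq C^\ell M^{2g+m}=C^\ell M^{\ell+2}.
\]
Since $M^2\leq q\ell^2$, this proves \eqref{eq-H2} for $Q_\ell$.

By Lemma \ref{lem-R}, $\|(2\pi e^{-u})^\ell R_\ell\|_q\leq C_0^\ell\,q\,(q\ell)^{\ell/2}$ for some constant $C_0$. This is a bound of the form \eqref{eq-H2}. For any $L>0$, we have $q^{\ell/2}\leq(\ell/2L)^{\ell/2}e^{Lq}$. With $2L=e^2C_0^2$, the norm is therefore at most $(\ell/e)^\ell e^{(L+1)q}\leq\ell!\,e^{(L+1)q}$. This proves \eqref{eq-H1} for $R_\ell$.
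\end{proof}

\subsection{Proof of Theorem \ref{thm-curve}}

Let $\ell=2g-2$. By Proposition \ref{prop-unif} and Lemmas \ref{lem-key} and \ref{lem-W},
\[
F_g=\bE Q_\ell+\bE R_\ell+O\big(|e^{\ell u}|\,(2\pi)^{-\ell}(\ell-1)!\big).
\]
By Lemma \ref{lem-R}, $|\bE R_\ell|\leq C^\ell\ell^{\ell/2}$. In view of \eqref{eq-hzbound}, the last two terms are therefore $O(|\chi_{g,0}e^{\ell u}|/g)$. For the first term, \eqref{eq-Q} and \eqref{eq-hz} give
\begin{align*}
\bE Q_\ell&=e^{\ell u}\sum_{k=0}^g\frac{\chi_{g-k,2k}}{2^kk!\,(1+u)^k}\\
&=\chi_{g,0}\,e^{\ell u}\sum_{k=0}^g\frac1{k!}\Big(\frac{-2\pi^2}{1+u}\Big)^k
\Big(1-\frac{2k}{2g-1}\Big)\frac{\zeta(2g-2k)}{\zeta(2g)} .
\end{align*}
We have $\zeta(2g-2k)=1+O(4^{k-g})$ for $0\leq k\leq g$. So the last sum equals $\exp(-2\pi^2/(1+u))+O(1/g)$. \qed

\section{Asymptotics of the Euler Characteristics}\label{sec-saddle}

In this section we deduce Theorem \ref{thm-main} from Theorem \ref{thm-curve} by integrating along contours on the spectral curve. Put
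\[
\ell=2g-2,\qquad \alpha=n/\ell,\qquad G(u)=\exp\big(-2\pi^2/(1+u)\big),
\]
and let $u_0\geq0$ be the solution of $\Lambda(u_0)=\alpha$.

\subsection{Reduction to a contour integral}

For $n=0$, the claim is Theorem \ref{thm-curve} at $u=0$. Indeed, in the topological case the terms with $k\geq2$ in \eqref{eq-mobius} add up to $O(g!)$, which is negligible.

For $n\geq1$, \eqref{eq-coeff} gives
\begin{equation}\label{eq-cauchy}
\frac{(-1)^n}{n!}\chi(\Mbar_{g,n})=\frac1{2\pi i}\oint F_g\,\frac{r'(u)}{r(u)^{n+1}}\,du ,
\end{equation}
where the contour is a small loop around $u=0$. We will show that this integral equals
\begin{equation}\label{eq-target}
\chi_{g,0}\,\frac{e^{\ell u_0}}{r(u_0)^n}\,\frac{G(u_0)}{\sqrt{\Lambda'(u_0)}}\,\frac{n^ne^{-n}}{n!}\big(1+O(g^{-1})\big).
\end{equation}
Since $n/r(u_0)=\ell/r'(u_0)=\ell e^{u_0}/(1+u_0)$, this is the formula of Theorem \ref{thm-main}.

\subsection{Small values of $n/g$}

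Let $\varphi(w)=w+O(w^2)$ be the local inverse of $r$. For small complex $w$ and $|\theta|\leq\pi$, put
\[
\Psi_w(\theta)=\frac{\varphi(we^{i\theta})-\varphi(w)}{w\varphi'(w)}-i\theta .
\]
This function is holomorphic in $w$, and $\Psi_0(\theta)=e^{i\theta}-1-i\theta$. In the coordinate $u$, the operator $w\pd_w$ is $\Lambda\pd_u$. Hence
\[
\Psi_w(\theta)=-\tfrac12\Lambda'(\varphi(w))\,\theta^2+O(\theta^3).
\]
By continuity of $\Psi_w(\theta)/\theta^2$, there are $\rho,c>0$ such that $\mathrm{Re}\,\Psi_w(\theta)\leq-c\theta^2$ for $|w|\leq2\rho$. Laplace's method then gives
\[
J(w,n):=\sqrt{\frac{n\Lambda'(\varphi(w))}{2\pi}}\int_{-\pi}^{\pi}e^{n\Psi_w(\theta)}\,\frac{G(\varphi(we^{i\theta}))}{G(\varphi(w))}\,d\theta=1+O(n^{-1}),
\]
uniformly for $|w|\leq2\rho$ and $n\geq1$. The function $J$ is holomorphic in $w$. So Cauchy's estimate yields, for $|w|\leq\rho$,
\begin{equation}\label{eq-J}
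J(w,n)=J(0,n)+O(|w|/n),\qquad J(0,n)=\sqrt{2\pi n}\,\frac{n^ne^{-n}}{n!}\asymp1.
\end{equation}

Let $\alpha_0=\Lambda(\varphi(\rho))$, and suppose that $\alpha\leq\alpha_0$. Take $w=r(u_0)\leq\rho$, so that $w\asymp n/\ell$. In \eqref{eq-cauchy}, use the contour $r(u)=we^{i\theta}$ and insert Theorem \ref{thm-curve}. The result is
\[
\chi_{g,0}\,\frac{e^{\ell u_0}}{w^n}\,G(u_0)\Big(\frac{J(w,n)}{\sqrt{2\pi n\Lambda'(u_0)}}+O\Big(\frac1{g\sqrt n}\Big)\Big).
\]
By \eqref{eq-J}, this equals \eqref{eq-target}.

\subsection{The range $\alpha_0\leq\alpha\leq\alpha_1$}

Put $h(u)=u-\alpha\log r(u)$. On $u>0$, its minimum is at $u_0$, and $h''(u_0)=\Lambda'(u_0)/\alpha$. By \eqref{eq-D},
\[
h(u_0)-\big(-1-\alpha\log(e-2)\big)=D(\alpha),
\]
which is bounded below by a positive constant in our range. Since $|r(-1)|=e-2$, we can fix $a\in(-1,-\log2)$ and $c>0$ such that
\begin{equation}\label{eq-gap}
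a-\alpha\log|r(a)|\leq h(u_0)-c\qquad(\alpha_0\leq\alpha\leq\alpha_1).
\end{equation}

We deform the contour in \eqref{eq-cauchy} to the rectangle with vertices $a\pm i\pi$ and $u_0\pm i\pi$. The function $F_g$ is holomorphic on this rectangle, and $r$ vanishes there only at $0$. Indeed, $r$ is increasing on $(-1,\infty)$, and a zero $s+ib$ with $0<|b|\leq\pi$ would satisfy $|b|<\pi$ and $2+s=b\cot b<1$.

By Theorem \ref{thm-curve}, the integrand is $O(|\chi_{g,0}|e^{\ell\,\mathrm{Re}\,h})$ on the contour. A direct computation gives
\begin{equation}\label{eq-modulus}
|r(s+ib)|^2-r(s)^2=e^{-2s}b^2+4e^{-s}\big((2+s)(1-\cos b)-b\sin b\big).
\end{equation}
We examine the sides in turn.

On the horizontal sides, $\mathrm{Re}\,r>2>r(u_0)$ and $\mathrm{Re}\,u\leq u_0$. So their contribution is exponentially smaller than $|\chi_{g,0}|e^{\ell h(u_0)}$.

On the left side, we use $1-\cos b-b\sin b\geq-b^2/2$ and $e^{-a}>2$. Then \eqref{eq-modulus} gives $|r(a+ib)|\geq|r(a)|$. By \eqref{eq-gap}, this side is also negligible.

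On the right side, we use $2(1-\cos b)\geq b\sin b$ for $|b|\leq\pi$. Then \eqref{eq-modulus} gives $\mathrm{Re}\,h(u_0+ib)\leq h(u_0)-c'b^2$ with a uniform $c'>0$. Since $r'(u_0)/r(u_0)=1/\alpha$, Laplace's method shows that \eqref{eq-cauchy} equals
\[
\chi_{g,0}\,\frac{e^{\ell h(u_0)}\,G(u_0)}{\alpha\sqrt{2\pi\ell h''(u_0)}}\big(1+O(g^{-1})\big)
=\chi_{g,0}\,\frac{e^{\ell u_0}}{r(u_0)^n}\,\frac{G(u_0)}{\sqrt{2\pi n\Lambda'(u_0)}}\big(1+O(g^{-1})\big).
\]
Here $n\asymp g$, so Stirling's formula gives \eqref{eq-target}.

Finally, $\Lambda(2.15)=4.13\ldots$, and at this value of $\alpha$ we have $D(\alpha)=3.15-3.08\ldots>0$. Hence $\alpha_c>4.1$, and the theorem covers $n\leq8g$ for large $g$. This completes the proof of Theorem \ref{thm-main}. \qed

\begin{proof}[Proof of Corollary \ref{cor-fixed}]
Since $\Lambda(u)=u+O(u^3)$, we have $u_0=n/\ell+O(n^3/\ell^3)$. For $n\leq\sqrt g$, Theorem \ref{thm-main} therefore gives
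\[
\chi(\Mbar_{g,n})=(-\ell)^n\chi_{g,0}\,e^{-2\pi^2}\big(1+O((1+n)/g)\big).
\]
Compare this with $\chi_{g,n}=(-1)^n\chi_{g,0}\,\ell(\ell+1)\cdots(\ell+n-1)$.
\end{proof}

\section{Applications to Cohomology and Lattice Point Counts}\label{sec-app}

\subsection{Proof of Corollary \ref{cor-coh}}

Part (1) follows from Theorem \ref{thm-main}, because $B_{2g}$ has the sign $(-1)^{g-1}$. For $n\leq8g$, the parameter $u$ is bounded and $n!\leq(8g)^n$. So the same theorem gives
\[
|\ctop(\Mbar_{g,n})|\geq c^g(2g)!\,n!.
\]
This is a lower bound for the odd cohomology when $g+n$ is even, and for the even cohomology when $g+n$ is odd. For $n\geq1$, the pull-back $H^*(\Mbar_{g,n-1})\to H^*(\Mbar_{g,n})$ is injective, and this gives the bound for the other parity after decreasing $c$.

It remains to bound $RH^*$. It is spanned by the classes of stable graphs decorated with monomials in $\psi$ and $\kappa$ classes \cite[Proposition 11]{gp}. Every stable graph is obtained by contracting some of the $3g-3+n$ edges of a trivalent graph whose vertices have genus zero. Cutting $g$ suitable edges of the trivalent graph gives a tree with $2g+n$ leaves. There are at most $4^{2g+n}$ such trees, at most $2^{2g+n}n!$ ways to choose and label the legs, and $(2g-1)!!$ ways to pair the other leaves. So there are at most $C^gg!\,n!$ stable graphs. Each has $O(g)$ vertices and half-edges, and hence at most $C^g$ decorations of degree at most $3g-3+n$. \qed

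\subsection{Proof of Theorem \ref{thm-dn}}

Since $\Nbar_{g,n}(0,\dots,0)=\corb(\Mbar_{g,n})$ by \cite{dn}, the claim on constant terms follows from Corollary \ref{cor-coh}.

The explicit formula is independent of the preceding sections. Let $N_{g,n}$ be Norbury's lattice point polynomials of $\cM_{g,n}$ for even arguments, and let $H_g(m)$ be the number of genus $g$ gluings of a $2m$-gon. Put $\cW_g(x)=\sum_mH_g(m)x^{-2m-1}$. We use four known facts.
\begin{enumerate}
\item[(a)] For even arguments, $\Nbar_{g,n}$ is the sum over stable graphs $\Gamma$ of $|\mathrm{Aut}\,\Gamma|^{-1}\prod_vN_{g_v,n_v}$, with the arguments at the edges set to zero \cite{dn}.
\item[(b)] $N_{g,n}$ is a polynomial of degree $3g-3+n$ in the $b_i^2$. In top degree, the coefficient of $\prod b_i^{2d_i}$ is $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g/(2^{5g-6+2n}\prod d_i!)$ \cite{no1}.
\item[(c)] For $g\geq1$, $\sum_{b>0\text{ even}}b\,N_{g,1}(b)e^{-bv}=2\sinh v\cdot\cW_g(2\cosh v)$ \cite{no2}.
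\item[(d)] $\cW_1=(x^2-4)^{-5/2}$ and $(x^2-4)\cW_g'-x\cW_g=\cW_{g-1}'''$. This is the Harer--Zagier recursion \cite{hz}.
\end{enumerate}

For odd $j$, the sum $\sum_{b>0\text{ even}}b^je^{-bv}$ is even in $v$ and has the principal part $j!/(2v^{j+1})$ at $v=0$. By (b) and (c), we may therefore write
\[
\cW_g=a_g\,s^{1/2-3g}\big(1+\beta_gs+O(s^2)\big),\qquad s=x-2,\quad a_g\neq0.
\]
Comparing the two leading orders in (d) gives $\beta_1=-5/8$ and
\[
(12g-4)\beta_g+3g+\frac12=12g\,\frac{2g-3}{2g-1}\,\beta_{g-1}\qquad(g\geq2).
\]
The solution is $\beta_g=-(12g^2+8g+5)/(40(2g-1))$.

Now substitute $s=v^2(1+v^2/12+\cdots)$. The right side of (c) becomes a multiple of
\[
v^{2-6g}\Big(1+\Big(\beta_g-\frac{6g-5}{24}\Big)v^2+\cdots\Big)
=v^{2-6g}\Big(1-\frac{12g^2-7g+5}{15(2g-1)}\,v^2+\cdots\Big).
\]
Using $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$, we obtain
\[
N_{g,1}(b)=\frac{b^{6g-4}-\frac25(3g-2)(12g^2-7g+5)\,b^{6g-6}+\cdots}{2^{5g-4}\,24^g\,g!\,(3g-2)!}.
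\]

By (a) and (b), the only other graph that contributes in degree at least $6g-6$ has one vertex and one loop. It contributes $\frac12N_{g-1,3}(b,0,0)$. Since $\langle\tau_{3g-3}\tau_0^2\rangle_{g-1}=1/(24^{g-1}(g-1)!)$, this adds $24g(3g-2)\,b^{6g-6}$ to the numerator. That proves the formula, and $12g^2-67g+5>0$ for $g\geq6$. \qed

\begin{Example}
For $g=1$ and $g=2$, the formula gives the values
\[
\Nbar_{1,1}=\frac{b^2+20}{48},\qquad
\Nbar_{2,1}=\frac{b^8}{1769472}+\frac{3b^6}{40960}+\cdots
\]
of \cite{dn}. For $g=6$, the numerator begins with $b^{32}-224\,b^{30}$.
\end{Example}

\end{document}
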